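\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\ii}{\mathcal{I}}
\newcommand{\ov}{\overline}
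\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[$p$-adic Chen-Ruan Cohomology and Crepant Resolutions]
{$p$-adic Chen-Ruan Cohomology and Crepant Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a projective crepant resolution of a tame orbifold in characteristic $p$ has the Hodge numbers and the integral crystalline cohomology predicted by Chen-Ruan theory. Over a finite field, the Frobenius module of the resolution is isomorphic to the orbifold Frobenius module. The result holds in every dimension and for every $p$, and assumes neither resolution of singularities nor a lift to characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}
The McKay correspondence computes the cohomology of a crepant resolution from the twisted sectors of an orbifold. Let $\sX$ be a smooth, proper, tame, Gorenstein Deligne-Mumford stack with projective coarse moduli scheme $X$, and let $Y\to X$ be a crepant resolution. Over $\bC$, the Hodge numbers of $Y$ are those of the Chen-Ruan cohomology \cite{ChR} of $\sX$. This was proved by Yasuda \cite{Y1} and Lupercio-Poddar \cite{LP}, after work of Batyrev \cite{Ba} and Denef-Loeser \cite{DL}. Over $\bF_q$, Rose \cite{Ro} constructed an orbifold Frobenius $F_{orb}$ on $\ell$-adic Chen-Ruan cohomology. From a theorem of Yasuda \cite{Y2} he deduced
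\begin{equation}\label{zeta}
Z(Y,t)=\det\bigl(1-F_{orb}\,t\mid H^*_{CR}(\ov{\sX},\bQ_\ell)\bigr),
\end{equation}
where the determinant is graded and both sides are formed with the arithmetic Frobenius.

Equation \eqref{zeta} records only the eigenvalues of Frobenius. In characteristic $p$ these determine neither the Hodge numbers, nor the de Rham cohomology, nor the torsion in crystalline cohomology. Our main theorem shows that the McKay correspondence holds for all of these. The Chen-Ruan groups in it are defined in Section \ref{inertia}.

\begin{thm}\label{main}
Let $k$ be a perfect field of characteristic $p>0$, with Witt ring $W$. Let $\sX$ be a smooth, proper, tame, Gorenstein Deligne-Mumford stack over $k$ with projective coarse moduli scheme $X$. Let $Y\to X$ be a projective crepant resolution.
\begin{enumerate}
\item For all $i,j$ we have $\dim_k H^j(Y,\Omega^i_Y)=h^{i,j}_{CR}(\sX)$.
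\item For every $n$ there is an isomorphism of $W$-modules
$$H^n_{crys}(Y/W)\cong H^n_{CR}(\sX/W).$$
If $k$ is finite, it can be chosen to carry the crystalline Frobenius $\varphi$ to $\varphi_{orb}$.
\item Let $\ell\ne p$ be a prime dividing the order of no stabilizer of $\sX$. For every $n$ there is an isomorphism of Galois modules
$$H^n(\ov Y,\bZ_\ell)\cong H^n_{CR}(\ov\sX,\bZ_\ell).$$
For $k=\bF_q$ it carries the arithmetic Frobenius to $F_{orb}$.
\end{enumerate}
\end{thm}

The theorem is additive. Its isomorphisms are not canonical, and we prove nothing about products or about arbitrary K-equivalences.

The earlier results use motivic integration, which yields an identity in a modified Grothendieck ring of varieties. Satriano and Usatine \cite{SU} recently extended that method to finite linearly reductive group schemes. The difficulty with (1) and (2) is to extract $p$-torsion information from such an identity when resolution of singularities is unavailable. Annala, Satriano and Sundbo \cite{ASS} show that Hodge numbers are additive on a restricted Grothendieck ring, and also that a universal homeomorphism can change them. For integral cohomology of K-equivalent complex varieties, see \cite{SS}.

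Our proof uses no arc spaces. We deform $\sX$ to the normal bundle of a locus of largest stabilizers and show that $Y$ deforms with it. The $\bG_m$-action on the two families gives a recursion (Proposition \ref{recursion}) which has the same form for $\sX$ and for $Y$, and which shrinks the stabilizers. Every space in the recursion is smooth and has a motive built from smooth projective varieties. We can therefore compute in the Grothendieck group of Chow motives without inverting $p$.

Several ideas are borrowed. The use of that Grothendieck group to detect integral cohomology goes back to Gillet and Soul\'e \cite{GS}, and we use it in the form given by Bondarko \cite{Bo}. The comparison of birational models through $\bG_m$-actions is due to Thaddeus \cite{Th} and W\l odarczyk \cite{Wl}, among others. The description of crepant divisors is that of Ito and Reid \cite{IR}, and Kaledin \cite{Ka} used the scaling action on a resolution in the symplectic McKay correspondence.

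Section \ref{classes} sets up the motivic classes and Section \ref{cone} constructs the deformation. The recursion is proved in Section \ref{torus}, and Theorem \ref{main} is deduced in Section \ref{frob}.

\emph{Conventions.} The field $k$ is perfect of characteristic $p$, and a bar denotes base change to $\ov k$. Stacks are separated and of finite type over $k$. As in \cite{Ro}, a smooth tame Deligne-Mumford stack is \emph{Gorenstein} if its generic stabilizers are trivial and every stabilizer acts on the tangent space with determinant $1$. We fix a positive integer $N$ prime to $p$, and a prime $\ell\nmid N$. The case $\ell=p$ is allowed and is the main one. Three lemmas are proved in the appendix.

\section{Inertia Stacks and $p$-adic Cohomology}\label{inertia}
For a smooth tame Deligne-Mumford stack $\sA$, let $\ii_\mu(\sA)$ be the cyclotomic inertia stack \cite[Section 3]{AGV}. It classifies representable morphisms $B\mu_r\to\sA$ for all $r\geq1$. It is smooth, and finite over $\sA$. We call its connected components the \emph{sectors} of $\sA$.

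On a sector $\sS$, the group $\mu_r$ acts on the pullback of $T_\sA$ through characters $\zeta\mapsto\zeta^{rb_i}$ with $0\le b_i<1$. We call the $b_i$ the \emph{weights} of the action and put $\age(\sS)=\sum b_i$. If $\sA$ is Gorenstein, all ages are integers.

Cohomology of stacks is taken on the \'etale site. In particular, $H^n_{crys}(\sA/W)=\varprojlim_m H^n(\sA,W_m\Omega^\bullet)$ for proper $\sA$.

\begin{defn}
For $\sX$ as in Theorem \ref{main}, set
\begin{align*}
h^{i,j}_{CR}(\sX)&=\sum_{\sS}\dim_k H^{j-\age(\sS)}\bigl(\sS,\Omega^{i-\age(\sS)}_\sS\bigr),\\
H^n_{CR}(\sX/W)&=\bigoplus_\sS H^{n-2\age(\sS)}_{crys}(\sS/W),\\
H^n_{CR}(\ov\sX,\bZ_\ell)&=\bigoplus_\sS H^{n-2\age(\sS)}\bigl(\ov\sS,\bZ_\ell(-\age(\sS))\bigr)\qquad(\ell\neq p).
\end{align*}
Here $\sS$ runs over the sectors of $\sX$. The operator $\varphi_{orb}$ acts on the summand of $H^n_{CR}(\sX/W)$ indexed by $\sS$ as $p^{\age(\sS)}\varphi$.
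\end{defn}

Over $\bF_q$, the Tate twist multiplies the arithmetic Frobenius by $q^{-\age(\sS)}$. The result is the operator $F_{orb}$ of \cite{Ro}.

\begin{defn}
A smooth proper Deligne-Mumford stack is \emph{admissible} if its coarse space is projective, the orders of its stabilizers divide $N$, and it has a vector bundle on which every stabilizer acts faithfully.
\end{defn}

A smooth stack that is representable and projective over an admissible stack is admissible. This applies to sectors, to projective bundles and to blow-ups along smooth centers.

\section{Motivic Classes}\label{classes}
Let $\Lambda=\bZ_{(\ell)}$. Let $DM$ be Voevodsky's category of effective geometric motives over $k$ with coefficients in $\Lambda$. Write $M(U)$ for the motive of a smooth scheme $U$, and put $\bL=\Lambda(1)[2]$. We use the following facts. They hold over any perfect field and do not require resolution of singularities.

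\begin{itemize}
\item Homotopy invariance, Mayer-Vietoris and the projective bundle formula hold. For a smooth closed $Z\subset U$ of codimension $c$ there is a Gysin triangle $M(U\setminus Z)\to M(U)\to M(Z)\otimes\bL^c$ \cite[Lectures 14 and 15]{MVW}.
\item Tensoring with $\bL$ is fully faithful \cite{Vo}.
\item Effective Chow motives form a full subcategory of $DM$, and $\operatorname{Hom}(M,M'[i])=0$ for such motives when $i>0$ \cite[Section 6.7]{BV}.
\end{itemize}

Let $\sD\subset DM$ be the thick subcategory generated by the effective Chow motives. Let $K$ be the Grothendieck group of effective Chow motives with respect to direct sums. The third fact and \cite[Theorems 4.3.2 and 5.3.1]{Bo} give $K_0(\sD)=K$. By the second fact, $\sD\otimes\bL^m$ is a thick subcategory of $\sD$. The classes of its objects lie in $\bL^mK$. Put
$$\widehat K=\varprojlim_m K/\bL^mK,\qquad R=\widehat K[\bL^{1/N}].$$
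The ring $R$ is free over $\widehat K$. Every integer polynomial in $\bL$ with constant term $1$ is a unit in $\widehat K$.

A smooth quasi-projective scheme $U$ is \emph{good} if $M(U)\in\sD$. It then has a class $[U]\in\widehat K$. Note that $[\bA^1]=1$ and $[\bG_m]=1-\bL$.

\begin{defn}
A \emph{framing} of a smooth Deligne-Mumford stack $\sU$ is a finite list of vector bundles, of ranks $r_a$ say, such that the fiber product $\Fr(\sU)$ of their frame bundles is a quasi-projective scheme. A framed stack is \emph{good} if $\Fr(\sU)$ is good. In that case we put
$$\{\sU\}=\gamma^{-1}[\Fr(\sU)],\qquad \gamma=\prod_a\prod_{i=1}^{r_a}(1-\bL^i).$$
\end{defn}

A stack that is representable and quasi-projective over a framed stack is framed by pullback. A quotient $[U/T]$ of a quasi-projective scheme by a split torus is framed so that $\Fr([U/T])=U$. With pulled back framings, the facts above give two rules.

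\begin{enumerate}
\item[(A)] Let $\sU'\subset\sU$ be a good smooth closed substack of codimension $c$. Then $\sU$ is good if and only if $\sU\setminus\sU'$ is good, and in that case $\{\sU\}=\{\sU\setminus\sU'\}+\bL^c\{\sU'\}$.
\item[(B)] Suppose that $\sU$ is good and that $\Fr(\sU')\to\Fr(\sU)$ is a Zariski locally trivial fibration in affine spaces. Then $\sU'$ is good and $\{\sU'\}=\{\sU\}$.
\end{enumerate}

In particular, passing to a $\bG_m$-torsor multiplies the class by $1-\bL$.

\begin{lem}\label{proper}
Let $\sA$ be admissible. There is an effective Chow motive $h(\sA)$ with the following properties.
\begin{enumerate}
\item For every framing, $\sA$ is good and $\{\sA\}=[h(\sA)]$.
\item If $\ell=p$, the Hodge and crystalline cohomology of $h(\sA)$ are those of $\sA$. If $\ell\neq p$, the same holds for geometric \'etale cohomology with coefficients in $\bZ_\ell$.
\end{enumerate}
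\end{lem}
\begin{proof}
This is proved in the appendix.
\end{proof}

\section{Deformation to the Normal Cone}\label{cone}
Each step of our induction introduces a new copy of $\bG_m$, so we work equivariantly from the start.

\begin{defn}
A \emph{triple} $(T,\sX,Y)$ consists of
\begin{enumerate}
\item a split torus $T$;
\item a $T$-torsor $\sX\to\sA$, where $\sA=[\sX/T]$ is admissible and $\sX$ is Gorenstein;
\item a $T$-equivariant projective crepant resolution $f:Y\to X$ of the coarse space $X$ of $\sX$.
\end{enumerate}
\end{defn}

The scheme $X$ is affine over the coarse space $A$ of $\sA$, and so it is quasi-projective. \'Etale locally on $A$ we have $\sA=[U/H]$ and $X=(U\times T)/H$, for a stabilizer $H$ and a homomorphism $H\to T$. Thus $[X/T]$ is a proper Deligne-Mumford stack with coarse space $A$. Its stabilizers are subgroups of $T$ of order dividing $N$.

Since $X$ has quotient singularities, it is $\bQ$-factorial. Hence there is an $f$-exceptional divisor $E$ such that $-E$ is $f$-ample. After replacing $E$ by a multiple, $Y$ is the blow-up of the ideal
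$$J=f_*\sO_Y(-E).$$
This ideal is $T$-invariant because $T$ is connected. So $[Y/T]$ is projective over $[X/T]$ and is admissible.

Let $x$ be a $\ov k$-point of $\sX$, with stabilizer $G$ and tangent space $V$. Write $V=V^G\oplus V'$ as representations. By tameness, $\ov\sX$ has the form $[U/G]$ over an \'etale neighborhood $U/G$ of $x$ in $\ov X$. We may take $U$ affine, with $U=U/G\times_{V/G}V$ for an \'etale map $U/G\to V/G$. After shrinking, every fixed scheme $U^g$ is connected. We call this a \emph{linear chart} at $x$.

\begin{lem}\label{homog}
On a linear chart, $J$ is the pullback of a homogeneous ideal $J'$ of $\ov k[V']^G$.
\end{lem}
\begin{proof}
We follow the argument of Ito and Reid. The ideal $J$ is defined by conditions $v(\,\cdot\,)\ge m_v$, where $v$ runs over the valuations of the exceptional prime divisors over the chart. Each such $v$ has log discrepancy $1$.

Let $w$ be a normalized divisorial valuation over $U$ lying above $v$. Its inertia group is cyclic, say of order $r$ with generator $g$. The ramification is tame, so $w$ has log discrepancy $r$ over $U$. Since $w$ is exceptional and $U$ is smooth, $r>1$.

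Let $g$ act on a uniformizer of $w$, modulo its square, by the root of unity $\zeta$. Choose linear coordinates on $V$ with $g^*x_i=\zeta^{a_i}x_i$ and $0\le a_i<r$. The element $g$ acts trivially on the residue field of $w$, so $w(x_i)\equiv a_i \pmod r$. Since $\det g=1$, the sum $\sum a_i$ is a positive multiple of $r$. The normal crossings pair $(U,\operatorname{div}\prod x_i)$ is log canonical, and therefore
$$r\ \ge\ \sum w(x_i)\ \ge\ \sum a_i\ \ge\ r.$$
Thus $w(x_i)=a_i$, and $w$ has log discrepancy $0$ for this pair. A divisor with this property is reached by successively blowing up strata \cite[Section 2.1]{Ko}. So $w$ is the monomial valuation along $U^g$ with weights $a_i$.

The valuation ideals of $w$ are therefore generated by monomials in the $x_i$ with $a_i>0$. These coordinates vanish on $V^G$, so they are linear forms on $V'$. Intersect the relevant monomial ideals of $\ov k[V']$ over all $v$ and $w$, and take $G$-invariants. This gives a homogeneous ideal $J'$. Both operations commute with \'etale base change, so $J'$ pulls back to $J$.
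\end{proof}

Suppose that $\sX$ is not a scheme. The locus where the stabilizer has the largest order is closed. On a linear chart at one of its points it is $[U^G/G]$, so it is smooth. Let $\sC$ be a connected component of this locus. It is $T$-stable. Let $I$ be its ideal and $c$ its codimension, and put
$$\wt\sX=\Spec_\sX\ \bigoplus_{j\in\bZ}I^js^{-j}\qquad(I^j=\sO_\sX\text{ for }j\le0).$$
The function $s:\wt\sX\to\bA^1$ is smooth. Its zero fiber $\sX_0$ is the normal bundle of $\sC$, and the complement of $\sX_0$ is $\sX\times\bG_m$. The torus $T'=T\times\bG_m$ acts on $\wt\sX$. We normalize the action so that $\lambda\in\bG_m$ multiplies normal vectors by $\lambda$ and acts on $\bA^1$ by $\lambda^{-1}$. Put
$$\wt\sX^+=\wt\sX\setminus(\sC\times\bA^1),\qquad \sX_0^+=\sX_0\setminus\sC.$$

Let $\wt X$ be the coarse space of $\wt\sX$. Let $\wt Y$ be the blow-up of $\wt X$ along the schematic closure of $V(J)\times\bG_m$. It carries an action of $T'$. We write $Y_0$, $\wt Y^+$ and $Y_0^+$ for its restrictions to the coarse spaces of $\sX_0$, $\wt\sX^+$ and $\sX_0^+$.

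\begin{prop}\label{deform}
\hfill
\begin{enumerate}
\item The scheme $\wt Y$ is smooth over $\bA^1$, and $\wt Y\setminus Y_0=Y\times\bG_m$.
\item At every $\bG_m$-fixed point of $Y_0$, the $\bG_m$-weights of the tangent space of $Y_0$ have sum $c$.
\item $(T',\wt\sX^+,\wt Y^+)$ and $(T',\sX_0^+,Y_0^+)$ are triples.
\end{enumerate}
\end{prop}
\begin{proof}
Take a linear chart at a point of $\sC$. The deformation of $V$ to the normal cone of $V^G$ is
$$V^G\times V'\times\bA^1\longrightarrow V,\qquad(u,v,s)\mapsto(u,sv).$$
So over the chart, $\wt X$ is \'etale over $V^G\times V'/G\times\bA^1$. Because $J'$ is homogeneous, the ideal we blow up is the pullback of $J'$ from the middle factor. Thus $\wt Y$ is \'etale locally $V^G\times Y'\times\bA^1$, where $Y'$ is the blow-up of $V'/G$ along $J'$.

By Lemma \ref{homog}, $Y'\to V'/G$ is a crepant resolution over a neighborhood of the origin. By homogeneity it is one everywhere. This proves (1), and shows that $\wt Y$ and $Y_0$ are crepant resolutions. The constant volume form on $V$ has degree $c$ in the coordinates of $V'$, and it pulls back to a nowhere vanishing form on $V^G\times Y'$. This proves (2).

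Finally, $[\wt\sX^+/T']$ is the blow-up of $\sA$ along $[\sC/T]$, and $[\sX_0^+/T']$ is its exceptional divisor. Both are admissible. The stacks $\wt\sX^+$ and $\sX_0^+$ are Gorenstein because $G$ acts on $V'$ faithfully and with determinant $1$. This proves (3).
\end{proof}

\section{Torus Actions}\label{torus}
Let $Z$ be a smooth stack with an action of a split torus $T$, such that $[Z/T]$ is a framed Deligne-Mumford stack with stabilizers of order dividing $N$. A sector of $[Z/T]$ determines a homomorphism $\mu_r\to T$. We regard it as an element of $\operatorname{Hom}(\bG_m,T)\otimes\bQ/\bZ$ and call it the \emph{label} of the sector. When the sectors with label $\tau$ are good, we put
$$S_\tau(Z/T)=\sum_{\sS\text{ with label }\tau}\bL^{\age(\sS)}\{\sS\}\ \in R.$$
If $[Z/T]$ is admissible, this is defined and independent of the framing, by Lemma \ref{proper}.

If $Z$ is a scheme, the sectors with label $\tau$ are the components of $[Z^\tau/T]$. The fixed scheme $Z^\tau$ is smooth even when $p\mid r$, because $\mu_r$ is linearly reductive. Labels for $T'$ are written as pairs $(\tau,\theta)$ with $\theta\in\bQ/\bZ$.

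\begin{prop}\label{recursion}
In the situation of Section \ref{cone}, let $Z$ denote either $\sX$ or $Y$. For every label $\tau$,
\begin{align*}
S_\tau(Z/T)={}&S_{(\tau,0)}(\wt Z^+/T')-\bL\,S_{(\tau,0)}(Z_0^+/T')\\
&+\frac{1-\bL}{1-\bL^c}\sum_{0<\theta\le1}\bL^{c\theta}\,S_{(\tau,-\theta)}(Z_0^+/T').
\end{align*}
Here $\theta$ is rational, and only $\theta\in\frac1N\bZ$ contribute.
\end{prop}

\begin{proof}
\emph{Step 1: notation.} If $Z=\sX$, let $P$ run over the sectors of $[\sC/T]$ with label $\tau$. If $Z=Y$, let $P$ run over the components of $[(Y_0^{\bG_m})^\tau/T]$. These are smooth and projective over $[X/T]$, since $Y_0^{\bG_m}$ lies over the zero section. In both cases $P$ is admissible, hence good.

Along $P$, decompose the tangent space of $Z_0$ under $\mu_r\times\bG_m$. This gives pairs of weights $(b_i,w_i)$ with $b_i\in[0,1)\cap\frac1N\bZ$ and $w_i\in\bZ$. We have $\sum w_i=c$. For $Y$ this is Proposition \ref{deform}(2). For $\sX$, exactly $c$ of the $w_i$ equal $1$ and the others vanish.

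For $\theta\ge0$ define
\begin{equation}\label{phi}
\phi_P(\theta)=\sum_i\bigl(b_i-\lfloor b_i-w_i\theta\rfloor\bigr)=c\theta+\sum_i\langle b_i-w_i\theta\rangle,
\end{equation}
where $\langle\,\cdot\,\rangle$ is the fractional part. This is a step function with non-negative values in $\frac1N\bZ$. Let $n_P^+(\theta)$ be the number of $i$ with $b_i-w_i\theta\in\bZ$ and $w_i>0$. Define $n_P^-(\theta)$ likewise, with $w_i<0$. The one-sided limits of $\phi_P$ are
\begin{equation}\label{jumps}
\phi_P(\theta+)=\phi_P(\theta)+n_P^+(\theta),\qquad\phi_P(\theta-)=\phi_P(\theta)+n_P^-(\theta).
\end{equation}
Moreover $\phi_P(\theta+1)=\phi_P(\theta)+c$. Put
$$\Theta=\sum_P\bL^{\phi_P(0+)}\{P\}.$$

For $Z=Y$ we use the Bia\l ynicki-Birula decomposition \cite{BB,He}, in the following form. Let $\bG_m$ act on a smooth quasi-projective scheme. The points whose limit as $\lambda\to0$ lies in a given fixed component form a smooth locally closed cell. The cell is a Zariski locally trivial fibration in affine spaces over that component, and its codimension is the number of negative weights there. An equivariant projective embedding orders the cells so that each partial union is closed in the union of all the cells. The same holds for $\lambda\to\infty$, with positive weights.

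In our situation the cells are $T$-stable. Since $\wt Y\to\wt X$ is proper, every point of $Y_0$ has a limit as $\lambda\to0$. For the same reason, a point of $\wt Y$ has a limit as $\lambda\to\infty$ exactly when it lies outside $\wt Y^+$.

\smallskip
\emph{Step 2: the cone.} We claim that for each rational $\theta\in(0,1]$,
\begin{equation}\label{onetheta}
(1-\bL)\,\bL^{c\theta}S_{(\tau,-\theta)}(Z_0^+/T')=\sum_P\bigl(\bL^{\phi_P(\theta-)}-\bL^{\phi_P(\theta+)}\bigr)\{P\}.
\end{equation}
The left side is read as zero if there is no sector with label $(\tau,-\theta)$.

Let $Z=Y$, and let $D$ be a component of the smooth scheme $Y_0^{(\tau,-\theta)}$. Put $D^+=D\cap Y_0^+$. The cells for $\lambda\to0$ cover $D$, and the cells for $\lambda\to\infty$ cover $D\setminus D^+$. Rules (A) and (B) show that $D$ and $D^+$ are good, and that
$$(1-\bL)\{[D^+/T']\}=\{[D^+/T]\}=\sum_{P\subset[D/T]}\bigl(\bL^{n_P^-(\theta)}-\bL^{n_P^+(\theta)}\bigr)\{P\}.$$
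The age of $(\tau,-\theta)$ is constant along $D$. By \eqref{phi} it equals $\phi_P(\theta)-c\theta$ for every $P\subset[D/T]$. Multiply the last equation by this common power $\bL^{\phi_P(\theta)}$ and sum over $D$. With \eqref{jumps}, this gives \eqref{onetheta}.

Let $Z=\sX$. Then $[\sX_0^+/T']$ is the projectivized normal bundle of $[\sC/T]$. Its sectors with label $(\tau,-\theta)$ are the projectivizations, over the various $P$, of the normal eigenbundles of weight $\theta$ modulo $\bZ$. Such an eigenbundle has rank $n_P^+(\theta)$, while $n_P^-(\theta)=0$. The sector has age $\sum\langle b_i-w_i\theta\rangle$. By (A) and (B), its class multiplied by $1-\bL$ is $(1-\bL^{n_P^+(\theta)})\{P\}$. This gives \eqref{onetheta} again.

Now sum \eqref{onetheta} over $0<\theta\le1$. For each $P$ the right side telescopes to $\bL^{\phi_P(0+)}-\bL^{\phi_P(1+)}$. Hence
\begin{equation}\label{conesum}
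(1-\bL)\sum_{0<\theta\le1}\bL^{c\theta}S_{(\tau,-\theta)}(Z_0^+/T')=(1-\bL^c)\,\Theta.
\end{equation}

\smallskip
\emph{Step 3: the family.} The sectors of $[Z_0/T]$ with label $\tau$ are good. For $Y$ this is Step 2 with $\theta=1$. For $\sX$ they are vector bundles over the $P$.

The function $s$ is smooth and $T$-invariant. It therefore cuts out a smooth divisor in each sector of $[\wt Z/T]$, and restriction to a fiber of $s$ does not change ages. Rule (A) gives
\begin{equation}\label{family}
S_\tau(\wt Z/T)=(1-\bL)\,S_\tau(Z/T)+\bL\,S_\tau(Z_0/T).
\end{equation}

Passing from $\wt Z$ to $\wt Z^+$, or from $Z_0$ to $Z_0^+$, removes one smooth stratum for each $P$ from the sectors with label $\tau$. For $Y$ this stratum is the cell for $\lambda\to\infty$. For $\sX$ it is $P\times\bA^1$ in the first case and $P$ in the second. The stratum always has class $\{P\}$. Its codimension is $n_P^+(0)$ in both cases, because the direction of $\bA^1$ has weight $-1$. The sector containing it has age $\phi_P(0)$. So the removed strata contribute $\Theta$.

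What remains is a $\bG_m$-torsor over the sectors with label $(\tau,0)$ of the quotient by $T'$. Therefore
\begin{align*}
S_\tau(\wt Z/T)&=(1-\bL)\,S_{(\tau,0)}(\wt Z^+/T')+\Theta,\\
S_\tau(Z_0/T)&=(1-\bL)\,S_{(\tau,0)}(Z_0^+/T')+\Theta.
\end{align*}
Substituting in \eqref{family} and dividing by $1-\bL$, we obtain
$$S_\tau(Z/T)=S_{(\tau,0)}(\wt Z^+/T')-\bL\,S_{(\tau,0)}(Z_0^+/T')+\Theta.$$
Together with \eqref{conesum}, this is the required formula.
\end{proof}

\begin{ex}
Let $T$ be trivial and let $\sC$ be a point of type $A_1$ on a surface, so that $c=2$. For $\sX$, the two sectors of $\sC=B\mu_2$ contribute $\bL^2$ and $\bL$ to $\Theta$. For $Y$ we have $Y_0=T^*\bP^1$. The only fixed component is $\bP^1$, with normal weight $2$, and it contributes $\bL(1+\bL)$.
\end{ex}

\begin{rem}
The weights $w_i$ on $Y_0$ can be divisible by $p$, although $\sX$ is tame. For a point of type $A_4$ and $p=3$, the weight $3$ occurs. This is why \eqref{onetheta} is needed for all rational $\theta$, including those for which the left side is zero.
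\end{rem}

\begin{thm}\label{motivic}
For every triple $(T,\sX,Y)$ and every label $\tau$,
$$S_\tau(\sX/T)=S_\tau(Y/T).$$
\end{thm}
\begin{proof}
Let $m$ be the largest order of a stabilizer of $\sX$. Let $\nu$ be the number of connected components of the locus where this order is attained. We use induction on $(m,\nu)$, ordered lexicographically.

If $m=1$, then $\sX=X$ is a smooth scheme. A crepant resolution of a smooth scheme is an isomorphism, so the two sides agree.

If $m>1$, choose $\sC$ as in Section \ref{cone}. A nonzero vector of $V'$ is not fixed by all of $G$, so the stabilizers of $\sX_0^+$ have order less than $m$. The complement of $\sX_0^+$ in $\wt\sX^+$ is $(\sX\setminus\sC)\times\bG_m$. Hence both triples in Proposition \ref{deform}(3) have smaller invariant $(m,\nu)$. By induction, the right side of Proposition \ref{recursion} is the same for $Z=\sX$ and for $Z=Y$.
\end{proof}

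\section{Hodge Numbers and Frobenius Actions}\label{frob}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be the least common multiple of the orders of the stabilizers of $\sX$. These act faithfully on the tangent bundle, because $\sX$ is tame with trivial generic stabilizers. So $\sX$ is admissible. Apply Theorem \ref{motivic} with the trivial torus. By Lemma \ref{proper}(1) we obtain
\begin{equation}\label{identity}
[h(Y)]=\sum_\sS\bL^{\age(\sS)}[h(\sS)]\qquad\text{in }\widehat K,
\end{equation}
where $\sS$ runs over the sectors of $\sX$.

Let $H$ be an additive functor from effective Chow motives to a Krull-Schmidt category. Suppose that, for some $m$, it kills all motives of the form $M\otimes\bL^m$. Then $M\mapsto[H(M)]$ factors through $K/\bL^mK$, so it is defined on $\widehat K$. In a Krull-Schmidt category, objects with the same class in the split Grothendieck group are isomorphic. Thus \eqref{identity} gives
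\begin{equation}\label{realize}
H(h(Y))\cong\bigoplus_\sS H\bigl(h(\sS)\otimes\bL^{\age(\sS)}\bigr).
\end{equation}
We apply this three times, each time using Lemma \ref{proper}(2).

For (1), take $\ell=p$ and $H=H^j(-,\Omega^i)$. Chow correspondences act on these groups \cite{CR}. Tensoring with $\bL$ shifts $(i,j)$ by $(1,1)$, so \eqref{realize} is the assertion.

For (2), take $\ell=p$ and $H=H^n_{crys}(-/W)$. Chow correspondences act integrally on these groups \cite{Gr,GM}, and finitely generated $W$-modules form a Krull-Schmidt category. This gives the isomorphism of $W$-modules.

Now let $k$ be finite, and regard all schemes as schemes over $\bF_p$. The absolute Frobenius commutes with finite correspondences. It therefore commutes with all morphisms of effective geometric motives, and so with Chow correspondences. Thus $H$ takes values in finitely generated $W$-modules with a semilinear operator $\varphi$. Endomorphism rings in this category are finite $\bZ_p$-algebras, so it is also Krull-Schmidt. Tensoring with $\bL$ shifts the degree by $2$ and multiplies $\varphi$ by $p$. Hence \eqref{realize} carries $\varphi$ to $\varphi_{orb}$.

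For (3), take the given $\ell$ and let $H$ be geometric \'etale cohomology in degree $n$. Its values are finitely generated $\bZ_\ell$-modules with a Galois action, and these again form a Krull-Schmidt category. Tensoring with $\bL$ shifts the degree by $2$ and twists by $\bZ_\ell(-1)$.
\end{proof}

\begin{cor}\label{degen}
In the situation of Theorem \ref{main},
$$\dim_k H^n_{dR}(Y)=\sum_\sS\dim_k H_{dR}^{n-2\age(\sS)}(\sS).$$
The Hodge-de Rham spectral sequence of $Y$ degenerates at $E_1$ if and only if that of every sector does. The crystalline cohomology of $Y$ is torsion-free if and only if that of every sector is.
\end{cor}
\begin{proof}
The formula follows from Theorem \ref{main}(2) and the universal coefficient sequence. Degeneration means that the sum of the Hodge numbers equals the total dimension of de Rham cohomology. The difference of these two numbers is non-negative. By Theorem \ref{main}(1) and the formula, the difference for $Y$ is the sum of the differences for the sectors. The last assertion follows from Theorem \ref{main}(2).
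\end{proof}

\begin{ex}
Let $k=\ov k$. Let a finite group $G$ of order prime to $p$ act faithfully on an abelian variety $A$, preserving a nonzero top form. The sectors of $[A/G]$ are the components of the stacks $[A^g/C(g)]$. Each $A^g$ is a disjoint union of abelian varieties, and the cohomology of the quotient is a direct summand of that of $A^g$. By Corollary \ref{degen}, every projective crepant resolution of $A/G$ has torsion-free crystalline cohomology and a degenerate Hodge-de Rham spectral sequence. This holds for $p<\dim A$ as well, and whether or not the action lifts to characteristic zero.
\end{ex}

\section{Appendix}
We prove Lemma \ref{proper} after two preliminary lemmas.

\begin{lem}\label{stiefel}
Let $U$ be a good scheme, $E$ a vector bundle of rank $r$ on $U$, and $j\ge r$. Let $U_j\to U$ be the bundle of surjections $\sO^j\to E$. Then $U_j$ is good, the cone of $M(U_j)\to M(U)$ lies in $\sD\otimes\bL^{j-r+1}$, and
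$$[U_j]=[U]\prod_{i=j-r+1}^j(1-\bL^i).$$
\end{lem}
\begin{proof}
Pull back to the flag bundle of $E$. By the projective bundle formula, this replaces the morphism $M(U_j)\to M(U)$ by a sum of Tate twists of itself, exactly one of which is untwisted. So we may assume that there are surjections $E=E_r\to E_{r-1}\to\dots\to E_0=0$, with $E_i$ of rank $i$.

The lifts to $E_i$ of a surjection $\sO^j\to E_{i-1}$ form an affine bundle. The lifts that are not surjective are those vanishing on the kernel of $\sO^j\to E_{i-1}$. They form an affine subbundle of codimension $j-i+1$. Apply homotopy invariance and the Gysin triangle for $i=1,\dots,r$.
\end{proof}

The next lemma refines a construction of Kresch and Vistoli \cite{KV}.

\begin{lem}\label{covers}
Let $\sA$ be admissible and connected. There are smooth projective schemes $B$ and $B'$ and finite, flat, generically \'etale morphisms $\pi:B\to\sA$ and $\pi':B'\to\sA$, of degrees prime to $\ell$, such that $B\times_\sA B'$ is smooth.
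\end{lem}
\begin{proof}
We make two successive general choices. If $k$ is finite, each can be made over a finite extension of degree prime to $\ell$, and we regard the result as a $k$-scheme.

Let $n=\dim\sA$, let $E$ be a faithful vector bundle, and take $j>n+1$. Let $\sQ=\bP((E\oplus\sO)^{\oplus j})$, of relative dimension $m$ over $\sA$. A nontrivial element of a stabilizer does not act on $E\oplus\sO$ by a scalar. So the points of $\sQ$ with nontrivial stabilizer have codimension at least $j$ in each fiber. They form a closed set of dimension less than $m$. Let $\sQ^\circ$ be its complement.

A twist of $\sO(N)$ by a line bundle from $\sA$ descends to an ample bundle on the coarse space of $\sQ$. Take its $a$-th power, with $a$ large and prime to $\ell$. Its sections generate $1$-jets on $\sQ^\circ$, and vanishing on any given curve imposes more than $n$ conditions on them.

Let $B$ be the common zero locus of $m$ general sections. It lies in $\sQ^\circ$ and is a smooth projective scheme. By the count of conditions, each successive section lowers the dimension of every fiber over $\sA$. Hence $\pi:B\to\sA$ is finite and flat, of degree $(aN)^m$.

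At a point of $\sQ^\circ$, consider the condition that the $m$ sections vanish and that their derivative along the fiber has corank at least $i$. It has codimension $m+i^2$. So for general $B$, the locus where $d\pi$ has corank at least $i$ has dimension at most $n-i^2$. In particular $\pi$ is generically \'etale, and the locus where $d\pi$ has rank $\rho$ has dimension at most $\rho$.

Choose $B'$ in the same way. The points of $B\times_\sA\sQ^\circ$ over the locus of rank $\rho$ form a set of dimension at most $m+\rho$. At such a point the map to $\sQ^\circ$ has differential of rank $m+\rho$. For the point to be a singular point of $B\times_\sA B'$, the $m$ new sections must vanish and an $m\times(m+\rho)$ matrix of derivatives must have rank less than $m$. This has codimension $m+\rho+1$. So for general $B'$ there is no singular point.
\end{proof}

\begin{proof}[Proof of Lemma \ref{proper}]
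We may assume that $\sA$ is connected. Choose $\pi$ and $\pi'$ as in Lemma \ref{covers}, and let $d=\deg\pi$. Let $e$ be $1/d$ times the direct image in $B\times B$ of the cycle of $B\times_\sA B$. It is a finite correspondence from $B$ to $B$ with coefficients in $\Lambda$.

For Part (1), take a framing by bundles $E_a$ of rank at most $r$. For $j\ge r$, let $\sA_j$ be the fiber product over $\sA$ of the bundles of surjections $\sO^j\to E_a$. It has trivial stabilizers and is open in a vector bundle over $\sA$, so it is a quasi-projective scheme. Put $B_j=B\times_\sA\sA_j$, with projections $\pi_j:B_j\to\sA_j$ and $\sigma:B_j\to B$.

Since $\pi_j\circ{}^t\pi_j=d$, the correspondence $e_j=\frac1d\,{}^t\pi_j\circ\pi_j$ is an idempotent on $M(B_j)$ with image $M(\sA_j)$. We have $\sigma\circ e_j=e\circ\sigma$, as both sides are $1/d$ times the cycle of $B_j\times_\sA B$. Because $\sigma$ is smooth and surjective, it follows that $e$ is idempotent. Define
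$$h(\sA)=(B,e).$$

The morphism $M(\sA_j)\to h(\sA)$ is a direct summand of $M(B_j)\to M(B)$. Apply Lemma \ref{stiefel} to each $E_a$ in turn. The cone of the second morphism, and hence of the first, lies in $\sD\otimes\bL^{j-r+1}$. So $\sA_j$ is good, and
$$[\sA_j]\equiv[h(\sA)]\pmod{\bL^{j-r+1}}.$$

Similarly $M(\Fr(\sA))$ is a summand of $M(\Fr(B))$, and $\Fr(B)$ is good by Lemma \ref{stiefel}. So $\sA$ is good. Now compute the class of $\Fr(\sA)\times_\sA\sA_j$ by applying Lemma \ref{stiefel} to each of its two projections. This gives
$$[\Fr(\sA)]\equiv\gamma\,[\sA_j]\pmod{\bL^{j-r+1}}.$$
Since $j$ is arbitrary, $\{\sA\}=[h(\sA)]$ in $\widehat K$.

For Part (2), let $H$ be one of the three cohomology theories. It is computed from $\Omega^i$, from the complexes $W_m\Omega^\bullet$, or from the sheaves $\bZ/\ell^m$. Each of these has trace maps for finite flat morphisms of smooth schemes; for the first two see \cite{CR} and \cite{Gr}. On the cohomology of smooth projective schemes, the trace is the action of the transposed graph. Traces are compatible with \'etale localization, so we obtain $\pi_*:H(B)\to H(\sA)$ with $\pi_*\pi^*=d$.

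Let $B''=B\times_\sA B'$, with projections $\alpha:B''\to B$ and $\beta:B''\to B'$. Then
$$\pi'^*\pi_*=\beta_*\alpha^*.$$
This identity already holds for the maps of sheaves. Indeed, a section of any of these sheaves on a smooth scheme is determined on a dense open set. Over the dense open set where $\pi$ is \'etale, both traces are sums over sheets.

We also have $\alpha\circ{}^t\beta\circ\beta=d\,e\circ\alpha$, since both sides are the cycle of $B''\times_\sA B$. Therefore
$$d\,\alpha^*e^*=\beta^*\beta_*\alpha^*=\beta^*\pi'^*\pi_*=\alpha^*\pi^*\pi_*.$$
The degree of $\alpha$ is prime to $\ell$, so $\alpha^*$ is injective. Hence $e^*=\frac1d\pi^*\pi_*$, and $\pi^*$ identifies $H(\sA)$ with $H(h(\sA))$. This identification commutes with Frobenius and with the Galois action, because $\pi^*$ does.
\end{proof}

\end{document}
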